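\documentclass{amsart}
\usepackage{amssymb}

\theoremstyle{plain}
\newtheorem{Thm}{Theorem}[section]
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Cor}[Thm]{Corollary}

\theoremstyle{definition}
\newtheorem{Def}[Thm]{Definition}
\newtheorem{Remark}[Thm]{Remark}
\newtheorem{Ex}[Thm]{Example}

\numberwithin{equation}{section}

\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\SAut}{\operatorname{SAut}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\Fin}{\operatorname{Fin}}
\newcommand{\Fix}{\operatorname{Fix}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Jac}{\operatorname{Jac}}
\newcommand{\rank}{\operatorname{rank}}
\newcommand{\ab}{\mathrm{ab}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Np}{\mathbb{N}^{+}}

\begin{document}

\begin{abstract}
For an arbitrary countable ring $R$, we will determine all of the
indecomposable characters of the stable general linear group $\GL(R)$.
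Each is the character of an invariant random subgroup, twisted by a
linear character of a relative $K_{1}$-group. For the stable automorphism
group of free groups, we will determine the indecomposable characters
which do not vanish on a Nielsen transformation. These are parametrized
by a finite group, a linear character of that group, and a sign. As a
consequence, the normalized traces of a Nielsen transformation in the
irreducible finite-dimensional unitary representations of $\Aut(F_{n})$
accumulate, as $n \to \infty$, exactly at $0$ and at the numbers $1/k$.
\end{abstract}

\title[Characters of stable automorphism groups]
{Characters of stable linear groups and of the stable automorphism
group of free groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\maketitle

\section{Introduction} \label{S:intro}

Thoma \cite{t} found all of the indecomposable characters of the group
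$\Fin(\mathbb{N})$ of finitary permutations of $\mathbb{N}$.
Vershik \cite{v1,v2} noticed that many of them give the probability that
a permutation fixes a random colouring of $\mathbb{N}$, and he suggested
that the characters of other groups should also come from nonfree
measure-preserving actions. Thomas \cite{th} made the connection exact
for $\Fin(\mathbb{N})$: the character of an ergodic invariant random
subgroup is an average of Thoma characters over the dual of an abelian
group of signs, and every Thoma character occurs in such an average.
In this paper, we will obtain descriptions of the same kind for the groups
\[
\GL(R) = \bigcup_{n} \GL_{n}(R)
\qquad \text{and} \qquad
\Aut_{\infty} = \bigcup_{n} \Aut(F_{n}),
\]
where $R$ is any countable unital ring and $F_{n}$ is the free group on
$x_{1}, \cdots, x_{n}$. The ring $R$ need not be commutative, Noetherian
or of finite stable rank.

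A {\em character\/} of a countable group $G$ is a positive definite
class function $\chi$ with $\chi(1) = 1$, and the extreme points of the
convex set of characters are said to be {\em indecomposable\/}.
An {\em invariant random subgroup\/}, or IRS, is a conjugation-invariant
probability measure $\nu$ on the space of subgroups of $G$. Its character
is $\chi_{\nu}(g) = \nu(\{\, H \mid g \in H \,\})$.

We begin with $\GL(R)$. If $J$ is a two-sided ideal of $R$, let
$\GL(R,J)$ be the kernel of $\GL(R) \to \GL(R/J)$, and let
\[
K_{1}(R,J) = \GL(R,J)/[\, \GL(R), \GL(R,J) \,]
\]
be the relative $K_{1}$-group of Bass \cite{bass}. If $V$ is a countable
left $R$-module, then
$J_{V} = \{\, r \in R \mid rV \text{ is finite} \,\}$
is a two-sided ideal. For each homomorphism
$\sigma: K_{1}(R,J_{V}) \to \T$ and each $g \in \GL_{n}(R)$, put
\begin{equation} \label{E:gl}
\chi^{\sigma}_{V}(g) =
\begin{cases}
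\sigma(g) \, / \, |\,(g-1)V^{n}\,|, &\text{if $g \in \GL(R,J_{V})$;} \\
0, &\text{otherwise.}
\end{cases}
\end{equation}
The denominator is finite exactly when $g \in \GL(R,J_{V})$, and it does
not depend on $n$. We adopt the convention that $1/|S| = 0$ for every
infinite set $S$.

\begin{Thm} \label{T:gl}
If $R$ is a countable unital ring, then the indecomposable characters of
$\GL(R)$ are precisely the functions $\chi^{\sigma}_{V}$. Furthermore,
$\chi^{\sigma}_{V} = \chi^{\sigma'}_{W}$ if and only if
$1/|AV^{m}| = 1/|AW^{m}|$ for all $n \times m$ matrices $A$ over $R$
(for all $n$, $m$) and $\sigma = \sigma'$.
\end{Thm}

\begin{Ex}
If $R = \mathbb{F}_{q}$, then we obtain the regular character and the
functions $\sigma(\det g) \, q^{-k \rank(g-1)}$ with $k \in \mathbb{N}$.
This is the theorem of Skudlarek \cite{s}. If $R$ is an infinite simple
ring, then $J_{V} = 0$ for every $V \neq 0$, and only the regular
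character and the linear characters remain. For fields, this goes back
to Kirillov \cite{ki}.
\end{Ex}

\begin{Remark}
The theorem also covers the elementary group $E(R)$. By Whitehead's
Lemma, on any finite subset of $E(R)$, conjugation by an element of
$\GL(R)$ agrees with an inner automorphism of $E(R)$. Hence each
character of $E(R)$ extends by zero to a character of $\GL(R)$.
Decomposing the extension and restricting, we see that every
indecomposable character of $E(R)$ is the restriction of some
$\chi^{\sigma}_{V}$.
\end{Remark}

Next we turn to $\Aut_{\infty}$. Let $F = \bigcup_{n} F_{n}$. For
$g \in \Aut(F_{n})$, let $\Jac(g)$ be the determinant of the image in
$\mathbb{Z}[F^{\ab}]$ of the matrix $(\partial g(x_{i})/\partial x_{l})$
of left Fox derivatives \cite{f}. The chain rule gives
\begin{equation} \label{E:chain}
\Jac(gh) = \Jac(g) \cdot g(\Jac(h)).
\end{equation}
Thus $\Jac(g)$ is a unit in a ring of Laurent polynomials, and we can write
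\[
\Jac(g) = \det(g) \, \kappa(g), \qquad \kappa(g) \in F_{n}^{\ab},
\]
where $\det(g) = \pm 1$ is the determinant of $g$ on $F_{n}^{\ab}$.
(Compare Morita \cite{m}.) Given a finite group $K$, a homomorphism
$\lambda: K \to \T$ and $\varepsilon \in \{0,1\}$, put
\begin{equation} \label{E:aut}
\chi_{K}^{\lambda,\varepsilon}(g) =
\frac{\det(g)^{\varepsilon}}{|K|^{n}}
\sum_{\substack{\xi \in \Hom(F_{n},K) \\ \xi \circ g = \xi}}
(\lambda \circ \xi)(\kappa(g)).
\end{equation}
Once again, this does not depend on $n$. Let $t$ be the Nielsen
transformation which sends $x_{2}$ to $x_{2}x_{1}$ and fixes the other
generators. Then $\chi_{K}^{\lambda,\varepsilon}(t) = 1/|K|$.

\begin{Thm} \label{T:aut}
The indecomposable characters $\chi$ of $\Aut_{\infty}$ with
$\chi(t) \neq 0$ are precisely the functions
$\chi_{K}^{\lambda,\varepsilon}$. Each of them determines $\varepsilon$
and the isomorphism type of the pair $(K,\lambda)$.
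\end{Thm}

The characters in these two theorems are related to invariant random
subgroups just as in \cite[Theorem 1.6]{th}. First let $V$ be as above,
let $C = \widehat{V}$ be the dual compact right module, and let
$\xi \in C^{\Np}$ be a Haar random row vector. For each subgroup
$B \leqslant K_{1}(R,J_{V})$, let $\nu^{B}_{V}$ be the law of the group
of those $g \in \GL(R,J_{V})$ which fix $\xi$ and whose class lies in $B$.
Similarly, let $\xi \in \Hom(F,K) = K^{\Np}$ be Haar random. For each
subgroup $B \leqslant \{\pm 1\} \times K^{\ab}$, let $\nu^{B}_{K}$ be
the law of the group of those $g \in \Aut_{\infty}$ such that
$\xi \circ g = \xi$ and $(\det(g), \xi(\kappa(g))) \in B$. All of these
IRSs are ergodic, since $\Fin(\Np)$ acts ergodically on a product measure.
In either case, let $B^{\perp}$ be the compact group of linear characters
which are trivial on $B$, with its Haar probability measure.

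\begin{Cor} \label{C:irs}
The decompositions of the characters of these IRSs into indecomposable
characters are
\[
\chi_{\nu^{B}_{V}} = \int_{B^{\perp}} \chi^{\sigma}_{V} \, d\sigma
\qquad \text{and} \qquad
\chi_{\nu^{B}_{K}} = \int_{B^{\perp}} \chi_{K}^{\lambda,\varepsilon}
\, d(\varepsilon,\lambda).
\]
In particular, every indecomposable character of $\GL(R)$ occurs in such
a decomposition, and $\chi^{\sigma}_{V}$ is itself the character of an
IRS if and only if $\sigma = 1$.
\end{Cor}

\begin{proof}
The probability that $g \in \GL_{n}(R)$ fixes $\xi$ is
$1/|C^{n}(g-1)| = 1/|(g-1)V^{n}|$. Both formulas now follow from the
fact that the average of the elements of $B^{\perp}$ is the indicator
function of $B$. Finally, the character of an IRS is nonnegative, and
$\chi^{\sigma}_{V}$ is not if $\sigma \neq 1$.
\end{proof}

Theorems \ref{T:gl} and \ref{T:aut} have a common source. Fix a variety
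of groups with a countable set of operators, each of which acts as an
endomorphism. Let $F$ be the free object on $x_{1}, x_{2}, \cdots$, let
$F_{n}$ be generated by $x_{1}, \cdots, x_{n}$, and let
$G = \bigcup_{n} \Aut(F_{n})$. The variety of all groups gives
$G = \Aut_{\infty}$, and the variety of right $R$-modules gives
$G = \GL(R)$. A {\em kernel\/} is a normal subgroup $N$ of $F$ which is
closed under the operators, and an {\em invariant random kernel\/} is a
$G$-invariant probability measure $\rho$ on the compact space of kernels.
The congruence subgroups
\[
G_{N} = \{\, g \in G \mid w^{-1}g(w) \in N \text{ for all } w \in F \,\}
\]
then form an IRS, with character
$\chi_{\rho}(g) = \rho(\{\, N \mid g \in G_{N} \,\})$. If $w \in F$ does
not involve $x_{j}$, let $t_{j}(w)$ be the {\em transvection\/} which
sends $x_{j}$ to $x_{j}w$ and fixes the other generators.

\begin{Thm} \label{T:general}
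Let $G$ be as above.
\begin{enumerate}
\item[(i)] If $\chi$ is an indecomposable character of $G$, then there is
a unique invariant random kernel $\rho$ such that
\begin{equation} \label{E:rho}
\chi(\, t_{n+1}(w_{1}) \cdots t_{n+m}(w_{m}) \,) =
\rho(\{\, N \mid w_{1}, \cdots, w_{m} \in N \,\})
\end{equation}
for all $n$, $m$ and $w_{1}, \cdots, w_{m} \in F_{n}$. This $\rho$ is
ergodic, and $|\chi| \leq \chi_{\rho}$ everywhere on $G$.
\item[(ii)] If $\rho$ is any ergodic invariant random kernel, then
$\chi_{\rho}$ is indecomposable.
\end{enumerate}
\end{Thm}

\begin{Remark} \label{R:short}
For $\Aut_{\infty}$, the classification stops short of the characters with
$\chi(t) = 0$. By Theorem \ref{T:general}, a list of these would include a
list of all infinite index ergodic invariant random kernels, and hence of
all nontrivial varieties of groups. For such characters, we prove only
what is stated in Theorem \ref{T:general}.
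\end{Remark}

Our last result concerns the groups $\Aut(F_{n})$ themselves. It is the
analogue of the asymptotic interpretation of Thoma's characters due to
Vershik--Kerov \cite{vk}.

\begin{Thm} \label{T:limit}
A character of $\Aut_{\infty}$ is indecomposable if and only if it is a
pointwise limit of indecomposable characters $\psi_{k}$ of groups
$\Aut(F_{n_{k}})$ with $n_{k} \to \infty$. Furthermore, each
$\chi_{K}^{\lambda,\varepsilon}$ is such a limit of normalized irreducible
characters of finite quotients.
\end{Thm}

\begin{Cor} \label{C:quantum}
As $n \to \infty$, the values $\operatorname{tr} \pi(t)/\dim \pi$, where
$\pi$ ranges over the irreducible finite-dimensional unitary
representations of $\Aut(F_{n})$, accumulate exactly at the points
$0, 1, \frac{1}{2}, \frac{1}{3}, \cdots$.
\end{Cor}

\begin{proof}
Any sequence of the corresponding normalized characters has a subsequence
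which converges pointwise on $\Aut_{\infty}$. By Theorems \ref{T:limit}
and \ref{T:aut}, the limit takes one of the listed values at $t$. Each
$1/k$ is attained by the last sentence of Theorem \ref{T:limit}, and then
$0$ is attained by a diagonal argument.
\end{proof}

The closest earlier work is the following. Besides \cite{ki,s}, the
characters of $\operatorname{SL}_{n}(\mathbb{Z})$, $n \geq 3$, were
classified by Bekka \cite{b}, and those of $\operatorname{EL}_{n}(R)$, for
commutative Noetherian $R$ and large $n$, by Lavi--Levit \cite{ll}.
Atar--Levit \cite{al} have recently used Skudlarek's theorem to classify
the IRSs of $\GL(\mathbb{F}_{q})$. The action of $\Aut_{\infty}$ on
$K^{\Np}$ was studied by Neretin \cite{n}, and automorphism-invariant
positive definite functions on free groups by Collins--Magee--Puder
\cite{cmp}. We know of no earlier classification result for the
characters of $\Aut_{\infty}$, or of $\GL(R)$ for general $R$.

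Several ideas in the proofs are borrowed. Weak limits of distant
conjugates are the basic tool of Olshanski's semigroup method and of
Okounkov's proof \cite{o} of Thoma's theorem. Averaging over commutators
with transvections is familiar from \cite{b,ki}. Lemma \ref{L:module}
extends results of Gnedin--Olshanski \cite{go} for finite fields and of
Bowen--Grigorchuk--Kravchenko \cite{bgk} for $\mathbb{Z}$. The use of a
spectral gap to show that a limit of characters is indecomposable comes
from Levit--Slutsky--Vigdorovich \cite{lsv}.

In Section \ref{S:kernel}, we will attach a random kernel to each
character and prove Theorem \ref{T:general}. Sections \ref{S:gl} and
\ref{S:aut} contain the proofs of Theorems \ref{T:gl} and \ref{T:aut}.
In both cases the main point is to compute the phase which is lost in the
inequality $|\chi| \leq \chi_{\rho}$. Theorem \ref{T:limit} will be proved
in Section \ref{S:limit}.

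Automorphisms are composed from right to left. For $I \subseteq \Np$, we
write $F_{I}$ for the subobject of $F$ generated by the $x_{i}$ with
$i \in I$. An automorphism is {\em supported\/} on $I$ if it maps $F_{I}$
onto itself and fixes the other generators. We regard $\Fin(\Np)$ as the
subgroup of $G$ which permutes the generators. If $g \in \Aut(F_{n})$,
then $g'$ always denotes the copy of $g$ which is supported on
$\{\, n+1, \cdots, 2n \,\}$, unless another copy is specified.

\section{The random kernel of a character} \label{S:kernel}

In this section, $F$ and $G$ are as in Theorem \ref{T:general}, and $\chi$
is an indecomposable character of $G$. By the standard correspondence
between characters and traces \cite[Chapter 11]{bh}, there are a finite
factor $\M$ with faithful normal trace $\tau$, and a unitary representation
$\pi$ of $G$ which generates $\M$, such that $\chi = \tau \circ \pi$. We
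will say that a unitary $u$ {\em fixes\/} a projection $Q$ if $uQ = Q$.
The unitaries which fix $Q$ form a group, and they fix every smaller
projection.

The map $w \mapsto t_{j}(w)$ is a homomorphism. If $g$ is supported on a
set which does not contain $j$, then
\begin{equation} \label{E:conj}
g \, t_{j}(w) \, g^{-1} = t_{j}(g(w)).
\end{equation}
For fixed $w \in F$ and $g \in G$, the number $\chi(t_{j}(w)g)$ is
independent of $j$ once $j$ is large, as we see by conjugating with
transpositions. Hence the weak limit
\[
T(w) = \lim_{j \to \infty} \pi(t_{j}(w))
\]
exists in $\M$. Clearly $T(w)^{*} = T(w^{-1})$, and by (\ref{E:conj}),
$\pi(g)T(w)\pi(g)^{*} = T(g(w))$. In particular, $\pi(t_{j}(v))$ commutes
with $T(w)$ for large $j$, and so $T(v)$ commutes with $T(w)$. Thus the
$T(w)$ are commuting normal contractions. Let $P(w)$ be the spectral
projection of $T(w)$ for the eigenvalue $1$. These projections commute, and
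\begin{equation} \label{E:equi}
\pi(g)P(w)\pi(g)^{*} = P(g(w)).
\end{equation}

\begin{Lem} \label{L:fix}
If $w$ does not involve $x_{j}$, then $\pi(t_{j}(w))$ fixes $P(w)$.
Conversely, if $\pi(t_{j}(w))$ fixes a projection $Q$ for all large $j$,
then $Q \leq P(w)$.
\end{Lem}

\begin{proof}
For large $k$, the transposition $(j\,k)$ fixes $w$ and so commutes with
$P(w)$. Hence $\tau(\pi(t_{j}(w))P(w)) = \tau(\pi(t_{k}(w))P(w))$. Letting
$k \to \infty$, this number is $\tau(T(w)P(w)) = \tau(P(w))$. It follows that
$\| \pi(t_{j}(w))P(w) - P(w) \|_{2} = 0$. For the converse, we have
$T(w)Q = Q$.
\end{proof}

\begin{Lem} \label{L:kernel}
There is an ergodic invariant random kernel $\rho$ such that
\[
\rho(\{\, N \mid w_{1}, \cdots, w_{m} \in N \,\}) =
\tau(P(w_{1}) \cdots P(w_{m}))
\]
for all $w_{1}, \cdots, w_{m} \in F$.
\end{Lem}

\begin{proof}
The joint distribution of the projections $P(w)$ is a probability measure
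$\rho$ on the subsets of $F$. It is $G$-invariant by (\ref{E:equi}). It is
ergodic because an invariant event gives a central projection of $\M$.
By Lemma \ref{L:fix}, $P(1) = 1$ and $P(v)P(w) \leq P(vw^{-1})$. Thus
$\rho$ concentrates on subgroups.

Let $v, w \in F$ and let $j \neq k$ be large. Since $t_{j}(v)$ fixes $w$,
the unitary $\pi(t_{j}(v))$ commutes with $P(w)$. Therefore the image of
$t_{j}(vwv^{-1}) = t_{j}(v)t_{j}(w)t_{j}(v)^{-1}$ fixes $P(w)$, and
$P(w) \leq P(vwv^{-1})$. If $\omega$ is an operator, let
$a = t_{k}(\omega(x_{j}))$. Then $\pi(a)$ commutes with $P(w)$, and by
(\ref{E:conj}),
\[
t_{k}(\omega(w)) = a^{-1} \, t_{j}(w) \, a \, t_{j}(w)^{-1}.
\]
The image of the right side fixes $P(w)$, and so $P(w) \leq P(\omega(w))$.
Thus $\rho$ concentrates on kernels.
\end{proof}

We will identify events concerning $N$ with the corresponding projections
in $\M$. If $g \in \Aut(F_{n})$, then $g \in G_{N}$ if and only if each of
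the elements $u_{i} = x_{i}^{-1}g(x_{i})$, $1 \leq i \leq n$, lies in $N$.
So the event that $g \in G_{N}$ is the projection
\[
P_{g} = P(u_{1}) \cdots P(u_{n}).
\]
This event is invariant under $g$, and hence $P_{g}$ commutes with $\pi(g)$.

\begin{Lem} \label{L:key}
For every $g \in G$, we have $\chi(g) = \tau(\pi(g)P_{g})$.
\end{Lem}

\begin{proof}
Let $g \in \Aut(F_{n})$, let $j_{1}, \cdots, j_{r} > n$ be distinct, and let
$i_{1}, \cdots, i_{r} \leq n$ be arbitrary. If
$h = \prod_{s} t_{j_{s}}(x_{i_{s}})$, then (\ref{E:conj}) gives
$h^{-1}gh = \bigl( \prod_{s} t_{j_{s}}(u_{i_{s}}) \bigr) g$. Apply $\chi$,
and let $j_{1}, \cdots, j_{r}$ tend to infinity one after another. We obtain
\[
\chi(g) = \tau(\, T(u_{1})^{k_{1}} \cdots T(u_{n})^{k_{n}} \pi(g) \,)
\quad \text{for all } k_{1}, \cdots, k_{n} \geq 0.
\]
The Ces\`{a}ro means of the powers of $T(u_{i})$ converge strongly to
$P(u_{i})$, and the lemma follows.
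\end{proof}

For a finite set $I \subseteq \Np$, let $\M_{I}$ be the von Neumann algebra
generated by the $\pi(g)$ with $g$ supported on $I$, together with the
$P(w)$ with $w \in F_{I}$. The next two lemmas are versions of Thoma's
multiplicativity criterion.

\begin{Lem} \label{L:indep}
If $I \cap I' = \emptyset$, then $\M_{I}$ and $\M_{I'}$ commute, and
$\tau(ab) = \tau(a)\tau(b)$ for all $a \in \M_{I}$ and $b \in \M_{I'}$.
\end{Lem}

\begin{proof}
The generators commute by (\ref{E:equi}). Conjugate $b$ by a finitary
permutation which fixes $I$ pointwise and moves $I'$ beyond $m$, and call
the result $b_{m}$. Then $\tau(ab_{m}) = \tau(ab)$, and $b_{m}$ commutes with
$\pi(\Aut(F_{m}))$. Every weak cluster point of $(b_{m})$ is therefore
central, and so is equal to the scalar $\tau(b)$.
\end{proof}

\begin{Lem} \label{L:criterion}
A character $\varphi$ of $G$ is indecomposable if and only if
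$\varphi(g g'^{-1}) = |\varphi(g)|^{2}$ for all $n$ and all
$g \in \Aut(F_{n})$.
\end{Lem}

\begin{proof}
The condition is necessary by Lemma \ref{L:indep}. Conversely, use
Choquet's theorem to write $\varphi = \int \psi \, d\psi$ as an integral of
indecomposable characters. If $\varphi$ satisfies the condition, then
\[
\int |\psi(g)|^{2} \, d\psi = \varphi(gg'^{-1}) =
\Bigl| \int \psi(g) \, d\psi \Bigr|^{2}.
\]
Hence $\psi(g) = \varphi(g)$ for almost every $\psi$, and $G$ is countable.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:general}]
(i) If $g = t_{n+1}(w_{1}) \cdots t_{n+m}(w_{m})$, then
$P_{g} = P(w_{1}) \cdots P(w_{m})$, and $\pi(g)$ fixes $P_{g}$ by
Lemma \ref{L:fix}. So Lemma \ref{L:key} gives (\ref{E:rho}). These
probabilities determine $\rho$ by inclusion-exclusion. For arbitrary $g$,
Lemma \ref{L:key} gives $|\chi(g)| \leq \tau(P_{g}) = \chi_{\rho}(g)$.

(ii) Write $\chi_{\rho} = \int \psi \, d\psi$, with each $\psi$
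indecomposable, and let $\rho_{\psi}$ be the random kernel of $\psi$.
The pair $\chi_{\rho}$, $\rho$ satisfies (\ref{E:rho}), and so
$\rho = \int \rho_{\psi} \, d\psi$. By ergodicity, $\rho = \rho_{\psi}$ for
some $\psi$. Applying Lemma \ref{L:indep} to this $\psi$, we obtain
\[
\chi_{\rho}(gg'^{-1}) = \tau(P_{g}P_{g'}) = \chi_{\rho}(g)^{2}.
\]
Now apply Lemma \ref{L:criterion}.
\end{proof}

\section{The proof of Theorem \ref{T:gl}} \label{S:gl}

In this section, $F = \bigoplus_{i} x_{i}R$ is the right module of column
vectors, written additively, and $G = \GL(R)$. Kernels are submodules, and
the elements $u_{i}$ are the columns of $g - 1$. Fix an indecomposable
character $\chi$, and keep the notation of Section \ref{S:kernel}. For an
$n \times m$ matrix $A$ over $R$, let $p(A)$ be the probability that every
column of $A$ lies in $N$. Thus $\tau(P_{g}) = p(g-1)$.

\begin{Lem} \label{L:module}
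There is a countable left $R$-module $V$ such that $p(A) = 1/|AV^{m}|$ for
all $n$, $m$ and all $n \times m$ matrices $A$.
\end{Lem}

\begin{proof}
The compact metrizable group $C_{0} = \Hom(R,\T)^{\mathbb{N}}$ is a right
$R$-module, with action $(cs)(r) = c(sr)$ in each coordinate. Choose $N$
according to $\rho$, and then choose independent Haar random linear
characters $\theta_{0}, \theta_{1}, \cdots$ of the group $F/N$. The map
\[
\xi: F \to C_{0}, \qquad
\xi(v) = (\, r \mapsto \theta_{k}(vr) \,)_{k \in \mathbb{N}},
\]
is a module homomorphism. Almost surely its kernel is $N$, and its law is
$G$-invariant.

In particular, the sequence $\xi_{i} = \xi(x_{i})$ is exchangeable. By
de~Finetti's theorem, given the limit $\mu$ of its empirical distributions,
the $\xi_{i}$ are independent with law $\mu$. An element of $G$ changes only
finitely many of the $\xi_{i}$, and so does not change $\mu$. Hence, for
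almost every $\mu$, the product measure $\mu^{\Np}$ is $G$-invariant. Thus
$\xi_{2} + \xi_{1}r$ has conditional law $\mu$ for each $r \in R$. Taking
$r = 1$, we see that $\mu * \mu = \mu$, and so $\mu$ is the Haar measure of a
closed subgroup $C \leqslant C_{0}$. Taking arbitrary $r$, we see that $C$ is
a submodule.

Given $C$, the conditional probability that the columns of $A$ lie in $N$ is
the Haar measure of the kernel of $c \mapsto cA$ on $C^{n}$. This is
$p_{C}(A) = 1/|C^{n}A|$. For the block diagonal matrix $A \oplus A$, we have
$p_{C}(A \oplus A) = p_{C}(A)^{2}$, while Lemma \ref{L:indep} gives
$p(A \oplus A) = p(A)^{2}$. Hence the random variable $p_{C}(A)$ has mean
$p(A)$ and variance zero. Since there are only countably many matrices,
there is some $C$ with $p_{C} = p$. Let $V = \widehat{C}$. The maps
$c \mapsto cA$ on $C^{n}$ and $v \mapsto Av$ on $V^{m}$ are dual to each
other. So their images are dual groups, and $1/|C^{n}A| = 1/|AV^{m}|$.
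\end{proof}

Let $J = J_{V}$. The group $AV^{m}$ is finite exactly when every entry of $A$
lies in $J$. Hence $P_{g} \neq 0$ exactly when $g \in \GL(R,J)$. By
Lemma \ref{L:key}, $\chi$ vanishes outside $\GL(R,J)$.

\begin{Lem} \label{L:scalar}
If $g \in \GL(R,J)$, then $\pi(g)P_{g} = \sigma(g)P_{g}$ for some scalar
$\sigma(g) \in \T$.
\end{Lem}

\begin{proof}
Suppose that $g \in \GL_{n}(R)$. We will run the proof of Whitehead's Lemma
on the range of $Q = P_{g}P_{g'}$. Consider the elements of $\GL_{2n}(R)$
\[
g = \begin{pmatrix} g & 0 \\ 0 & 1 \end{pmatrix}, \qquad
U(A) = \begin{pmatrix} 1 & A \\ 0 & 1 \end{pmatrix}, \qquad
L(A) = \begin{pmatrix} 1 & 0 \\ A & 1 \end{pmatrix}.
\]
The projection $Q$ is the event that $N$ contains
$(g-1)R^{n} \oplus (g-1)R^{n}$. This submodule is preserved by $g$, $U(1)$
and $L(-1)$, and so their images under $\pi$ commute with $Q$. Moreover,
\begin{align*}
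g \, U(1) \, g^{-1} U(1)^{-1} &= U(g-1), \\
g \, L(-1) \, g^{-1} L(-1)^{-1} &= L((g-1)g^{-1}).
\end{align*}
Each right side is a product of transvections $t_{j}(v)$ with $v$ in the
above submodule. By Lemma \ref{L:fix}, its image fixes $Q$. Therefore, on
the range of $Q$, the operator $\pi(g)$ commutes with $\pi(U(1))$ and
$\pi(L(-1))$. It then also commutes there with $\pi(s)$, where
\[
s = U(1)L(-1)U(1) = \begin{pmatrix} 0 & 1 \\ -1 & 0 \end{pmatrix}.
\]
Since $sgs^{-1} = g'$, it follows that $\pi(g)Q = \pi(g')Q$. Equivalently,
\[
(\, \pi(g)P_{g} \,)(\, \pi(g')P_{g'} \,)^{*} = P_{g}P_{g'}.
\]
Taking traces and using Lemma \ref{L:indep}, we obtain
$|\tau(\pi(g)P_{g})|^{2} = \tau(P_{g})^{2}$. Thus $\pi(g)P_{g}$ is a unitary
of $P_{g}\M P_{g}$ whose normalized trace has modulus $1$. Such a unitary is
a scalar.
\end{proof}

We can now finish the proof of Theorem \ref{T:gl}. Let $g, h \in \GL(R,J)$.
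The columns of $g - 1$ and $h - 1$ have entries in $J$, and so
$P_{g}P_{h} \neq 0$. Since $G_{N}$ is a group, $P_{g}P_{h} \leq P_{gh}$. Hence
\[
\sigma(gh)P_{g}P_{h} = \pi(g)\pi(h)P_{g}P_{h} = \sigma(g)\sigma(h)P_{g}P_{h}.
\]
Thus $\sigma$ is a homomorphism. By (\ref{E:equi}), it is invariant under
conjugation by $\GL(R)$, and so it factors through $K_{1}(R,J)$. Lemmas
\ref{L:key} and \ref{L:module} now show that $\chi = \chi^{\sigma}_{V}$.

Conversely, let $V$ and $\sigma$ be arbitrary. The function $\chi^{1}_{V}$
gives the Haar measure of the fixed set of $g$ in $\widehat{V}^{\Np}$, and so
is a character. The extension of $\sigma$ by zero is a character, because
$\sigma$ is a conjugation-invariant homomorphism on a normal subgroup. Hence
their product $\chi^{\sigma}_{V}$ is a character. By (\ref{E:gl}), it
satisfies $\chi^{\sigma}_{V}(gg'^{-1}) = |\chi^{\sigma}_{V}(g)|^{2}$, and so
it is indecomposable by Lemma \ref{L:criterion}. Finally, for a rectangular
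block $A$, we have $|\chi^{\sigma}_{V}(U(A))| = 1/|AV^{m}|$. So the character
determines these numbers, hence $J_{V}$, and then $\sigma$. This completes
the proof of Theorem \ref{T:gl}.

\section{The proof of Theorem \ref{T:aut}} \label{S:aut}

In this section, $F$ is the free group and $G = \Aut_{\infty}$. Besides the
transvections, we will use the automorphisms
\[
\iota_{j}: x_{j} \mapsto x_{j}^{-1}
\qquad \text{and} \qquad
c_{j}(w): x_{j} \mapsto w x_{j} w^{-1},
\]
where $w$ does not involve $x_{j}$ and the other generators are fixed.
Directly from the definition,
\begin{equation} \label{E:jac}
\Jac(t_{j}(w)) = 1, \qquad \Jac(\iota_{j}) = -x_{j}^{-1}, \qquad
\Jac(c_{j}(w)) = w.
\end{equation}
The left transvection $x_{j} \mapsto wx_{j}$ is
$\iota_{j}t_{j}(w^{-1})\iota_{j}$. By Nielsen's theorem, every element of
$\Aut(F_{n})$ is a product of automorphisms of the forms $\iota_{i}$ and
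$t_{i}(x_{k})$ with $i, k \leq n$. We first find generators for the congruence
subgroups which will occur.

\begin{Def} \label{D:elem}
Let $N \trianglelefteq F$. An automorphism is {\em $N$-elementary\/} if it has
the form $heh^{-1}$, where $h \in G$, the pair $(e,v)$ is one of
\[
(\, t_{j}(w), w \,), \qquad (\, \iota_{j}, x_{j} \,), \qquad
(\, c_{j}(w), x_{j} \,),
\]
and $h(v) \in N$. We will call $h(v)$ a {\em witness\/}. Let $E_{N}$ be the
group generated by the $N$-elementary automorphisms.
\end{Def}

The $N$-elementary automorphisms lie in $G_{N}$ and are closed under inverses.
They are also closed under conjugation by $G_{N}$, since $G_{N}$ preserves
$N$. Thus $E_{N} \trianglelefteq G_{N}$.

\begin{Lem} \label{L:generate}
If $N$ contains infinitely many of the $x_{j}$, then $G_{N} = E_{N}$.
\end{Lem}

\begin{proof}
Let $g \in G_{N} \cap \Aut(F_{n})$. Choose distinct generators
$y_{1}, \cdots, y_{n} \in N$ from among the $x_{j}$ with $j > n$. In this
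proof, we will use generators rather than their indices as subscripts. For
each $\mathbf{w} = (w_{1}, \cdots, w_{n}) \in (F_{n})^{n}$, let
$b_{\mathbf{w}} = \prod_{i} t_{y_{i}}(w_{i})$, and let
$b = b_{(x_{1}, \cdots, x_{n})}$. Let $s$ exchange each $x_{i}$ with $y_{i}$,
and let $g' = sgs^{-1}$.

By (\ref{E:conj}),
\[
bgb^{-1}g^{-1} = \prod_{i} t_{y_{i}}(\, x_{i} \, g(x_{i})^{-1} \,) \in E_{N}.
\]
Also $bsb^{-1}$ sends $x_{i}$ to $y_{i}x_{i}$ and $y_{i}$ to $y_{i}^{-1}$. It
is a product of left transvections by the $y_{i}$ and of the inversions
$\iota_{y_{i}}$, and so it lies in $E_{N}$. Since it conjugates $bgb^{-1}$ to
$bg'b^{-1}$, we conclude that $bg'b^{-1} \in G_{N}$ and that
\begin{equation} \label{E:move}
g \equiv bg'b^{-1} \pmod{E_{N}}.
\end{equation}

Next we claim that for each automorphism $f$ supported on the $y_{i}$, and each
$\mathbf{w}$, there exists $\mathbf{w}'$ such that
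$b_{\mathbf{w}'} f b_{\mathbf{w}}^{-1} \in E_{N}$. The set of $f$ with this
property is closed under products. So it suffices to treat $\iota_{y_{i}}$ and
$t_{y_{i}}(y_{k})$. In both cases, we take $w'_{l} = w_{l}$ for $l \neq i$.
Then $b_{\mathbf{w}'} f b_{\mathbf{w}}^{-1}$ fixes every generator except
$y_{i}$.
\begin{enumerate}
\item[(a)] If $f = \iota_{y_{i}}$, let $w'_{i} = w_{i}^{-1}$. The image of
$y_{i}$ is $w_{i}y_{i}^{-1}w_{i}^{-1}$, and so the automorphism is
$c_{y_{i}}(w_{i})\iota_{y_{i}}$.
\item[(b)] If $f = t_{y_{i}}(y_{k})$, let $w'_{i} = w_{i}w_{k}^{-1}$. The image
of $y_{i}$ is $y_{i}w'_{i}y_{k}w_{k}w_{i}^{-1}$, and so the automorphism is
$t_{y_{i}}(w'_{i}y_{k}w_{i}'^{-1})$.
\end{enumerate}
Both of these lie in $E_{N}$, which proves the claim.

Thus $b_{\mathbf{w}'}g'b^{-1} \in E_{N}$ for some $\mathbf{w}'$. Since
$bg'b^{-1} \in G_{N}$, it follows that
\[
b \, b_{\mathbf{w}'}^{-1} = \prod_{i} t_{y_{i}}(x_{i}w_{i}'^{-1})
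\]
lies in $G_{N}$. This means that each $x_{i}w_{i}'^{-1} \in N$, and so
$b \, b_{\mathbf{w}'}^{-1} \in E_{N}$. Hence $bg'b^{-1} \in E_{N}$, and
(\ref{E:move}) gives $g \in E_{N}$.
\end{proof}

Now fix an indecomposable character $\chi$ with $\chi(t) \neq 0$, and keep the
notation of Section \ref{S:kernel}. By (\ref{E:rho}), the number $p = \chi(t)$
is the probability that $x_{1} \in N$. In particular, $p > 0$.

\begin{Lem} \label{L:finite}
Almost surely, $N$ contains infinitely many of the $x_{j}$, and $F/N$ is finite.
\end{Lem}

\begin{proof}
By Lemma \ref{L:indep}, the events $x_{j} \in N$ are independent, and each has
probability $p$. This gives the first statement. Let
$w_{1}, \cdots, w_{k} \in F_{n}$, and let $B$ be the event that these elements
lie in distinct cosets of $N$. Fix $j > n$. The transvection
$t_{j}(w_{i}^{-1})$ fixes $F_{n}$ pointwise and sends $x_{j}$ to
$x_{j}w_{i}^{-1}$. So, by invariance and Lemma \ref{L:indep},
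\[
\rho(\, B \cap \{ x_{j}w_{i}^{-1} \in N \} \,) =
\rho(\, B \cap \{ x_{j} \in N \} \,) = p \, \rho(B).
\]
As $i$ varies, the events on the left are disjoint subsets of $B$. Hence
$\rho(B) = 0$ whenever $k > 1/p$, and so $|F/N| \leq 1/p$ almost surely.
\end{proof}

Next we extract the phases. Each $\iota_{j}$ and $c_{j}(w)$ sends each
generator to a conjugate of itself or of its inverse. Therefore their images
commute with all of the projections $P(x_{k})$.

\begin{Lem} \label{L:phase}
There are $\varepsilon \in \{0,1\}$ and a homomorphism $\Lambda$ from $F^{\ab}$
to the unitary group of $\M$ with the following properties.
\begin{enumerate}
\item[(i)] $\pi(\iota_{j})P(x_{j}) = (-1)^{\varepsilon}P(x_{j})$ for all $j$.
\item[(ii)] $\pi(c_{j}(w))P(x_{j}) = \Lambda(w)P(x_{j})$ whenever $w$ does not
involve $x_{j}$.
\item[(iii)] $\pi(g)\Lambda(w)\pi(g)^{*} = \Lambda(g(w))$ for all $g \in G$.
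\item[(iv)] $\Lambda(w)$ commutes with every $P(v)$, and it fixes $P(w)$.
\end{enumerate}
\end{Lem}

\begin{proof}
Suppose that $j \neq k$ and that $w$ involves neither $x_{j}$ nor $x_{k}$. Let
$Q = P(x_{j})P(x_{k})$, and let $r$ send $x_{j}$ to $x_{k}$ and $x_{k}$ to
$x_{j}^{-1}$. The Nielsen moves
\[
(x,y) \to (xy, y) \to (xy, x^{-1}) \to (y, x^{-1})
\]
express $r$ as a product of left and right transvections by
$x_{j}^{\pm 1}$ and $x_{k}^{\pm 1}$. So $\pi(r)$ fixes $Q$, by
Lemma \ref{L:fix} and (\ref{E:equi}). Since $r \, c_{j}(w) \, r^{-1} = c_{k}(w)$
and $r \iota_{j} r^{-1} = \iota_{k}$, we obtain
\begin{equation} \label{E:patch}
\pi(c_{j}(w))Q = \pi(c_{k}(w))Q
\qquad \text{and} \qquad
\pi(\iota_{j})Q = \pi(\iota_{k})Q.
\end{equation}

List the indices of the generators which are not involved in $w$ as
$j_{1} < j_{2} < \cdots$, and let
$Q_{l} = P(x_{j_{l}}) \prod_{s < l}(1 - P(x_{j_{s}}))$. By Lemma \ref{L:finite},
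$\sum_{l} Q_{l} = 1$. Hence
\[
\Lambda(w) = \sum_{l} \pi(c_{j_{l}}(w))Q_{l}
\]
is a unitary, and it satisfies (ii) by (\ref{E:patch}). In the same way, there is
a unitary $S$ with $SP(x_{j}) = \pi(\iota_{j})P(x_{j})$ for all $j$. These
unitaries commute with all of the $P(x_{k})$.

By Lemma \ref{L:finite}, an identity in $\M$ holds provided that it holds after
multiplication on the right by $P(x_{j})P(x_{k})$ for all sufficiently large
$j \neq k$. For such $j$, $k$, the following statements are true.
\begin{itemize}
\item $\iota_{j}^{2} = 1$, and a given $g \in G$ commutes with $\iota_{j}$.
\item $c_{j}(v)$ commutes with $c_{k}(w)$, and $c_{j}(v)c_{j}(w) = c_{j}(wv)$.
\item $g \, c_{j}(w) \, g^{-1} = c_{j}(g(w))$, and $c_{j}(w)$ fixes a given
$v \in F$.
\item $c_{j}(w)$ is the product of a left transvection by $w$ and a right
transvection by $w^{-1}$, so that its image fixes $P(w)$.
\end{itemize}
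The first shows that $S$ is a central involution of the factor $\M$, which gives
(i). The second shows that the $\Lambda(w)$ commute and define a homomorphism on
$F^{\ab}$. The last two give (iii) and (iv).
\end{proof}

Extend $\Lambda$ to the group $\pm F^{\ab}$ by setting
$\Lambda(-1) = (-1)^{\varepsilon}$.

\begin{Lem} \label{L:formula}
For every $g \in G$, we have $\pi(g)P_{g} = \Lambda(\Jac(g))P_{g}$.
\end{Lem}

\begin{proof}
Let $Z(g) = \Lambda(\Jac(g))^{*}\pi(g)$. By (\ref{E:chain}) and
Lemma \ref{L:phase}(iii), $Z$ is a unitary representation of $G$. By
Lemma \ref{L:phase}(iv), it satisfies $Z(h)P(v)Z(h)^{*} = P(h(v))$. If $(e,v)$ is
one of the three pairs in Definition \ref{D:elem}, then $Z(e)$ fixes $P(v)$. This
follows from (\ref{E:jac}) together with Lemma \ref{L:fix} for the first pair,
with Lemma \ref{L:phase}(i) and (iv) for the second, and with
Lemma \ref{L:phase}(ii) for the third. Consequently $Z(heh^{-1})$ fixes $P(h(v))$
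for every $h \in G$.

Now consider a factorization $g = \prod_{l} h_{l}e_{l}h_{l}^{-1}$, where each
$(e_{l},v_{l})$ is one of the three pairs. The event that all of the witnesses
$h_{l}(v_{l})$ lie in $N$ is the projection $\prod_{l} P(h_{l}(v_{l}))$, and $Z(g)$
fixes it. There are countably many such factorizations. By Lemmas
\ref{L:generate} and \ref{L:finite}, the corresponding events cover the event
$g \in G_{N}$, up to a null set. Hence $Z(g)$ fixes $P_{g}$.
\end{proof}

By Lemma \ref{L:phase}, the commuting operators $P(w)$ and $\Lambda(w)$ have as
their joint distribution a $G$-invariant random pair $(N,\ell)$, where
$\ell: F/N \to \T$ is a homomorphism. This distribution is ergodic, since $\M$ is
a factor. By Lemma \ref{L:finite}, the pair $(F/N, \ell)$ has only countably many
possible isomorphism types. So it is almost surely isomorphic to a fixed pair
$(K,\lambda)$ with $K$ finite. Given $(N,\ell)$, choose uniformly at random one of
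the surjections $\xi: F \to K$ with kernel $N$ and $\lambda \circ \xi = \ell$. The
law of $\xi$ is $G$-invariant.

We claim that this law is the Haar measure on $K^{\Np}$. Condition on the values
$\xi(x_{1}), \cdots, \xi(x_{n})$, and suppose that they generate $K$. By invariance
under the $t_{j}(w)$ with $j > n$ and $w \in F_{n}$, the tuple
$(\xi(x_{n+1}), \cdots, \xi(x_{n+m}))$ is then uniform on $K^{m}$. The probability
that the first $n$ values generate $K$ tends to $1$ as $n \to \infty$. By
exchangeability, $(\xi(x_{1}), \cdots, \xi(x_{m}))$ is uniform, as claimed.

Lemmas \ref{L:key} and \ref{L:formula} now give
\[
\chi(g) = \tau(\, \Lambda(\Jac(g))P_{g} \,) =
\det(g)^{\varepsilon} \int_{\xi \circ g = \xi} (\lambda \circ \xi)(\kappa(g)) \, d\xi
= \chi_{K}^{\lambda,\varepsilon}(g).
\]

Conversely, let $K$, $\lambda$, $\varepsilon$ be arbitrary, and put
$c(g,\xi) = \det(g)^{\varepsilon}(\lambda \circ \xi)(\kappa(g))$. By (\ref{E:chain}),
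\begin{equation} \label{E:cocycle}
c(gh,\xi) = c(g,\xi) \, c(h, \xi \circ g).
\end{equation}
For each $\xi$, the function $c(\,\cdot\,,\xi)$ is thus a linear character of the
stabilizer of $\xi$, and its extension by zero is positive definite. Also
$c(hgh^{-1},\xi) = c(g, \xi \circ h)$ whenever $g$ fixes $\xi \circ h$. Since $G$
preserves the Haar measure on $K^{\Np}$, it follows that
$\chi_{K}^{\lambda,\varepsilon}$ is a character. For $g \in \Aut(F_{n})$, the
integrands for $g$ and $g'^{-1}$ depend on disjoint sets of coordinates, and their
product is the integrand for $gg'^{-1}$. So $\chi_{K}^{\lambda,\varepsilon}$ is
indecomposable by Lemma \ref{L:criterion}.

It remains to recover the parameters. First,
$\chi_{K}^{\lambda,\varepsilon}(\iota_{1}t) = (-1)^{\varepsilon}/|K|$. Next, let
$w, w_{1}, \cdots, w_{m} \in F_{n}$ and $j > n + m$. The value of the character at
\[
t_{n+1}(w_{1}) \cdots t_{n+m}(w_{m}) \, c_{j}(w) \, t_{j+1}(x_{j})
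\]
is $|K|^{-1}$ times the integral of $\lambda(\xi(w))$ over the set where
$\xi(w_{1}) = \cdots = \xi(w_{m}) = 1$. These integrals determine the joint law of
$\ker \xi$ and $\lambda \circ \xi$. Since $\xi$ is almost surely onto, they determine
$(K,\lambda)$ up to isomorphism. This completes the proof of Theorem \ref{T:aut}.

\section{An asymptotic interpretation of Theorem \ref{T:aut}} \label{S:limit}

In this section, we will prove Theorem \ref{T:limit}. Let $\SAut(F_{n})$ be the
kernel of $\det$ on $\Aut(F_{n})$. It is generated by the set $\Sigma_{n}$ of
automorphisms $x_{i} \mapsto x_{i}x_{k}^{\pm 1}$ and
$x_{i} \mapsto x_{k}^{\pm 1}x_{i}$, where $i \neq k$. We will use the following form
of the estimate of Kaluba--Kielak--Nowak \cite{kkn} for its Kazhdan constant.

\begin{Thm} \label{T:kkn}
There is a constant $c > 0$ such that the following holds for all sufficiently large
$n$. If $v$ is a vector in a unitary representation of $\SAut(F_{n})$, and $v_{0}$ is
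its projection onto the invariant vectors, then
\[
\max_{s \in \Sigma_{n}} \| sv - v \| \geq \frac{c}{\sqrt{n}} \, \| v - v_{0} \|.
\]
\end{Thm}

\begin{Lem} \label{L:almost}
There is a constant $D$ such that if $n \geq 2m$ is sufficiently large, $\psi$ is an
indecomposable character of $\Aut(F_{n})$, and $g \in \Aut(F_{m})$, then
\[
\bigl| \, \psi(gg'^{-1}) - |\psi(g)|^{2} \, \bigr| \leq D m^{2}/n.
\]
\end{Lem}

\begin{proof}
Write $\psi = \tau \circ \pi$, where $\pi$ generates a finite factor $\M$, and let
$\Aut(F_{n})$ act on $L^{2}(\M,\tau)$ by conjugation. Let $v$ be the average of
$\pi(\alpha g \alpha^{-1})$ over all permutations $\alpha$ of $x_{1}, \cdots, x_{n}$.

Each $s \in \Sigma_{n}$ is supported on two indices. So it commutes with
$\alpha g \alpha^{-1}$ for all but a proportion of at most $2m/n$ of the $\alpha$, and
therefore moves $v$ by at most $4m/n$. Theorem \ref{T:kkn} gives
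$\| v - v_{0} \|_{2} \leq 4m/(c\sqrt{n})$. The subgroup $\SAut(F_{n})$ is normal of
index $2$, and $v$ is fixed by a transposition. Hence $v_{0}$ is fixed by all of
$\Aut(F_{n})$. Since $\M$ is a factor, $v_{0}$ is the scalar $\tau(v) = \psi(g)$. Thus
\[
0 \leq \tau(vv^{*}) - |\psi(g)|^{2} \leq 16m^{2}/(c^{2}n).
\]

On the other hand, $\tau(vv^{*})$ is the average of
$\psi(\alpha g \alpha^{-1} \beta g^{-1} \beta^{-1})$ over all pairs of permutations
$\alpha$, $\beta$. Except for a proportion of at most $m^{2}/n$ of the pairs, the images
of $\{1, \cdots, m\}$ under $\alpha$ and $\beta$ are disjoint, and then this value is
$\psi(gg'^{-1})$. So $|\tau(vv^{*}) - \psi(gg'^{-1})| \leq 2m^{2}/n$.
\end{proof}

If $\chi$ is a pointwise limit as in Theorem \ref{T:limit}, then Lemma \ref{L:almost}
gives $\chi(gg'^{-1}) = |\chi(g)|^{2}$ for all $g$. So $\chi$ is indecomposable by
Lemma \ref{L:criterion}.

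Conversely, suppose that $\chi$ is indecomposable. Write its restriction to
$\Aut(F_{n})$ as an integral $\int \psi \, d\mu_{n}(\psi)$ of indecomposable characters.
For $g \in \Aut(F_{m})$ and large $n$, Lemmas \ref{L:almost} and \ref{L:criterion} give
\[
\int |\psi(g) - \chi(g)|^{2} \, d\mu_{n}(\psi) =
\int |\psi(g)|^{2} \, d\mu_{n}(\psi) - \chi(gg'^{-1}) \leq Dm^{2}/n.
\]
Hence, for each finite subset of $\Aut_{\infty}$ and all large $n$, most of the
components $\psi$ are close to $\chi$ on that subset. Choosing one such component for
each $n$, along an exhaustion by finite subsets, we obtain a sequence which converges
pointwise to $\chi$.

Finally, by (\ref{E:aut}) and (\ref{E:cocycle}), the restriction of
$\chi_{K}^{\lambda,\varepsilon}$ to $\Aut(F_{n})$ is the normalized character of the
monomial representation
\[
(g \cdot f)(\xi) = c(g,\xi) \, f(\xi \circ g)
\]
on the functions $f: \Hom(F_{n},K) \to \mathbb{C}$. The values of $c(g,\xi)$ lie in a
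fixed finite group of roots of unity, and so this representation has finite image. Its
components are therefore normalized irreducible characters of a finite quotient of
$\Aut(F_{n})$. This completes the proof of Theorem \ref{T:limit}.

\begin{thebibliography}{99}

\bibitem{al} N.~Atar and A.~Levit,
{\em Invariant random subgroups of the finitary special linear group over a finite
field\/}, preprint (2026), arXiv:2611.03960.

\bibitem{bass} H.~Bass,
{\em $K$-theory and stable algebra\/},
Publ. Math. IH\'{E}S {\bf 22} (1964), 5--60.

\bibitem{b} B.~Bekka,
{\em Operator-algebraic superrigidity for $SL_{n}(\mathbb{Z})$, $n \geq 3$\/},
Invent. Math. {\bf 169} (2007), 401--425.

\bibitem{bh} B.~Bekka and P.~de la Harpe,
{\em Unitary representations of groups, duals, and characters\/},
Math. Surveys Monogr. {\bf 250}, Amer. Math. Soc., 2020.

\bibitem{bgk} L.~Bowen, R.~Grigorchuk and R.~Kravchenko,
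{\em Characteristic random subgroups of geometric groups and free abelian groups of
infinite rank\/}, Trans. Amer. Math. Soc. {\bf 369} (2017), 755--781.

\bibitem{cmp} B.~Collins, M.~Magee and D.~Puder,
{\em Automorphism-invariant positive definite functions on free groups\/},
arXiv:1906.01518.

\bibitem{f} R.~H.~Fox,
{\em Free differential calculus. I\/},
Ann. of Math. {\bf 57} (1953), 547--560.

\bibitem{go} A.~Gnedin and G.~Olshanski,
{\em A $q$-analogue of de Finetti's theorem\/},
Electron. J. Combin. {\bf 16} (2009), R78.

\bibitem{kkn} M.~Kaluba, D.~Kielak and P.~W.~Nowak,
{\em On property (T) for $\Aut(F_{n})$ and $SL_{n}(\mathbb{Z})$\/},
Ann. of Math. {\bf 193} (2021), 539--562.

\bibitem{ki} A.~A.~Kirillov,
{\em Positive definite functions on a group of matrices with elements from a discrete
field\/}, Dokl. Akad. Nauk SSSR {\bf 162} (1965), 503--505.

\bibitem{ll} O.~Lavi and A.~Levit,
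{\em Characters of the group $\operatorname{EL}_{d}(R)$ for a commutative Noetherian
ring $R$\/}, Adv. Math. {\bf 419} (2023).

\bibitem{lsv} A.~Levit, R.~Slutsky and I.~Vigdorovich,
{\em Spectral gap and character limits in arithmetic groups\/}, arXiv:2308.05562.

\bibitem{m} S.~Morita,
{\em Abelian quotients of subgroups of the mapping class group of surfaces\/},
Duke Math. J. {\bf 70} (1993), 699--726.

\bibitem{n} Yu.~A.~Neretin,
{\em Several remarks on groups of automorphisms of free groups\/}, arXiv:1306.6035.

\bibitem{o} A.~Okounkov,
{\em Thoma's theorem and representations of the infinite bisymmetric group\/},
Funct. Anal. Appl. {\bf 28} (1994), 100--107.

\bibitem{s} H.-L.~Skudlarek,
{\em Die unzerlegbaren Charaktere einiger diskreter Gruppen\/},
Math. Ann. {\bf 223} (1976), 213--231.

\bibitem{t} E.~Thoma,
{\em Die unzerlegbaren, positiv-definiten Klassenfunktionen der abz\"{a}hlbar
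unendlichen, symmetrischen Gruppe\/}, Math. Z. {\bf 85} (1964), 40--61.

\bibitem{th} S.~Thomas,
{\em Characters and invariant random subgroups of the finitary symmetric group\/},
arXiv:1812.02694.

\bibitem{v1} A.~M.~Vershik,
{\em Nonfree actions of countable groups and their characters\/},
J. Math. Sci. {\bf 174} (2011), 1--6.

\bibitem{v2} A.~M.~Vershik,
{\em Totally nonfree actions and the infinite symmetric group\/},
Mosc. Math. J. {\bf 12} (2012), 193--212.

\bibitem{vk} A.~M.~Vershik and S.~V.~Kerov,
{\em Asymptotic theory of the characters of a symmetric group\/},
Funct. Anal. Appl. {\bf 15} (1981), 246--255.

\end{thebibliography}

\end{document}
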